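\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\zip}{\mathsf{zip}}
\newcommand{\unzip}{\mathsf{unzip}}

\title[Mutation invariance in characteristic two]{Mutation invariance of Khovanov--Rozansky homology in characteristic two}
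\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conway mutation preserves the HOMFLYPT polynomial and its $GL(N)$ specializations. Bloom and Wehrli showed that it also preserves $GL(2)$ link homology over the two-element field. Working over that field, we prove that mutant knots have the same $GL(N)$ homology for every $N$, in its reduced, unreduced and equivariant forms. We also prove that triply graded homology, and $GL(N)$ homology for $N$ a power of two, are preserved by arbitrary mutations of links. The main tool is the orientation-free evaluation of foams in characteristic two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov and Rozansky categorified the quantum $GL(N)$ link invariant \cite{KR08a} and the HOMFLYPT polynomial \cite{KR08b}. The first of these theories has a combinatorial construction through foams \cite{QR16,RW20,ETW18}. The Robert--Wagner formula evaluates a closed foam as a signed sum over its colorings, and the universal construction \cite{BHMV95} turns this evaluation into state spaces of planar webs. The state spaces of the resolutions of a link diagram form a complex over the ring of symmetric polynomials in $N$ variables.

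Orientations enter the evaluation only through its signs. Modulo two, a coloring contributes the product of its decorations, divided by powers of the sums $X_i+X_j$. This is the starting point of the unoriented $SL(3)$ theory of Khovanov and Robert \cite{KR21} and of the unoriented $SL(4)$ theory of Khovanov, Przytycki, Robert and Silvero \cite{KPRS23}. We borrow that idea and apply it to a question about links.

A Conway mutation cuts a four-ended tangle out of a link and puts it back after a half-turn. For two of the three half-turns the orientation of the tangle has to be reversed. Mutation does not change the HOMFLYPT polynomial, and it is a long-standing question whether it can change Khovanov--Rozansky homology.

Much is known for $N=2$. Wehrli \cite{Weh03} found mutant links with different integral Khovanov homology. Over $\F$, invariance was proved by Wehrli \cite{Weh10} for mutations that preserve components and by Bloom \cite{Blo10} in general. For the Bar-Natan deformation see \cite{Sal18,KWZ19}. Recently Kotelskiy, Watson and Zibrowius \cite{KWZ26} treated reduced Khovanov homology over any field, for component-preserving mutations. For $N>2$ the closest result we know is due to Jaeger \cite{Jae11}. It concerns reduced homology for odd $N$, and triply graded homology of knots, with rational coefficients. It covers only the half-turn which does not reverse the orientation.

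The present paper answers the question in characteristic two. We prove the following.
\begin{itemize}
\item For every $N\ge 2$, the homotopy type of the equivariant $GL(N)$ complex is preserved by component-preserving mutations. This includes all mutations of knots (Theorem~\ref{thm:main}).
\item If $N$ is a power of two, $GL(N)$ homology is preserved by all mutations of links (Theorem~\ref{thm:power}). For odd $N$ this is false (Example~\ref{ex:odd}).
\item Triply graded homology is preserved by all mutations of links (Theorem~\ref{thm:homfly}).
\end{itemize}

In Section~\ref{sec:tangles} mutations are reduced to one operation on diagrams, a reflection followed by orientation reversal. In Section~\ref{sec:foams} we recall foam evaluation and note that, in characteristic two, it is insensitive to this operation and commutes with translating all variables by a common amount. Infinitesimal forms of the translation symmetry appear in \cite{Shu14,Wan21,QRSW22}.

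In Section~\ref{sec:states} we describe the category of foams with four thin endpoints. It is a polynomial extension, in one variable $t$, of a category on which mutation acts trivially, and mutation acts on $t$ by a translation. For $N=2$ the smaller category is the algebra used in \cite{KWZ19}.

In Section~\ref{sec:mutation} we show in two ways that this translation does not change the complex of a tangle. The first combines a divided difference with the homotopy that slides a dot along a strand. This device comes from \cite{Weh10,Jae11}, and the description in Section~\ref{sec:states} is what makes it apply to the equivariant theory for all $N$. The second way translates every dot in the tangle at once. In Section~\ref{sec:homfly} the same translation gives an isomorphism of triply graded complexes.

Our arguments leave the following questions open.
\begin{itemize}
\item Do mutant knots have the same $GL(N)$ and triply graded homology over $\Q$, or over $\Z$? Remark~\ref{rem:signs} explains where we need characteristic two.
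\item Does Theorem~\ref{thm:main} extend to knots colored by higher exterior powers?
\item Does Theorem~\ref{thm:power} fail for every even $N$ which is not a power of two?
\end{itemize}

\section{Tangles and mutations}\label{sec:tangles}

Let $L\subset S^3$ be an oriented link, and fix a ball whose boundary meets $L$ transversely in four points. Two of the points are incoming and two are outgoing. Identify the ball with the standard one so that the points form a square on the equator. Each fixed-point-free involution $\pi$ of the four points is then induced by a half-turn of the ball. Two of these involutions exchange incoming with outgoing points, and we call them \emph{reversing}. The third is their product.

\begin{definition}
The \emph{mutant} $L^\pi$ is obtained by applying the half-turn that induces $\pi$ to the part of $L$ in the ball. If $\pi$ is reversing, we also reverse all strands in the ball, including the closed ones. The mutation is \emph{component-preserving} if $\pi$ sends each of the four points to a point on the same component of $L$.
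\end{definition}

The half-turns and the identity form a normal subgroup of the mapping class group of the sphere with four marked points \cite[Section 2.2.5]{FM12}. Hence $L^\pi$ does not depend on the identification with the standard ball. Mutating first by one reversing involution and then by the other gives the third mutant.

The two arcs of $L$ inside the ball pair up the four points, and so define a reversing involution $\pi_{\mathrm{in}}$. The arcs outside define a reversing involution $\pi_{\mathrm{out}}$. Neither is changed by mutation, since the three involutions commute.

\begin{lemma}\label{lem:components}
A component-preserving mutation has $\pi\in\{\pi_{\mathrm{in}},\pi_{\mathrm{out}},\pi_{\mathrm{in}}\pi_{\mathrm{out}}\}$.
\end{lemma}

\begin{proof}
If $\pi_{\mathrm{in}}\ne\pi_{\mathrm{out}}$, the list contains all three involutions. If they are equal, the four points lie on two components of $L$, and only $\pi_{\mathrm{in}}$ preserves these.
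\end{proof}

From now on a \emph{tangle} is a diagram in a rectangle with incoming endpoints $1,2$ at the bottom and outgoing endpoints $3,4$ at the top, numbered from left to right. We write $\cl(T'T)$ for the link diagram obtained by stacking two tangles and closing up as for a two-strand braid. A braid word on $n+2$ strands gives a tangle by closing the last $n$ strands on the right, or the first $n$ strands on the left. We call such tangles right and left \emph{partial closures}.

Let $\rho$ be the operation which reflects a diagram in a horizontal line, exchanges over- and underpasses, and reverses all orientations. In space this is a half-turn followed by orientation reversal, so it preserves the sign of every crossing. It permutes the endpoints of a tangle by $(13)(24)$. It takes a partial closure of a braid word to the partial closure of the same word read backwards.

\begin{lemma}\label{lem:form}
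Let $\pi$ be reversing. There are a right partial closure $T$ and a left partial closure $T'$ such that $\cl(T'T)$ represents $L$ and $\cl(T'\rho(T))$ represents $L^\pi$. If $\pi=\pi_{\mathrm{in}}$, then $T$ has an arc from $1$ to $3$. If $\pi=\pi_{\mathrm{out}}$, then $T'$ has such an arc.
\end{lemma}

\begin{proof}
Every permutation of the four points is induced by a mapping class. So we may place the incoming points at $1,2$ and their images under $\pi$ at $3,4$, in this order. This gives tangles with all the required properties, except that they need not be partial closures.

Alexander's braiding argument applies to each tangle relative to its endpoints. Turn all crossings to point upward. Then pull the downward arcs, one at a time, over the rest of the diagram to the chosen side.
\end{proof}

\section{Foams and their evaluation}\label{sec:foams}

\subsection{Evaluation and its symmetries}

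Fix $N\ge2$. Let
\[
R=\F[X_1,\dots,X_N]^{S_N}=\F[E_1,\dots,E_N],\qquad \deg X_i=2,
\]
and put
\[
p(x)=\prod_{i=1}^N(x+X_i)=x^N+E_1x^{N-1}+\dots+E_N.
\]

We use $GL(N)$ webs and foams as in \cite{RW20}. Edges and facets are oriented and have a thickness, and thickness is additive at vertices and seams. A facet of thickness $k$ may be decorated by a symmetric polynomial in $k$ variables. Edges and facets of thickness one are called \emph{thin}, and the variable on a thin facet is called a \emph{dot}.

A \emph{coloring} $c$ gives each facet of thickness $k$ a set of $k$ pigments from $\{1,\dots,N\}$, so that at each seam the largest set is the disjoint union of the other two. Colorings of webs are defined in the same way. For a closed foam $F\subset\R^3$, the facets carrying exactly one of the pigments $i,j$ form a closed orientable surface $F_{ij}(c)$. Let $P(F,c)$ be the product of the decorations, each evaluated at the variables $X_i$ indexed by the pigments of its facet.

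\begin{definition}
The \emph{evaluation} of $F$ is
\begin{equation}\label{eq:eval}
\langle F\rangle=\sum_c\frac{P(F,c)}{\prod_{i<j}(X_i+X_j)^{\chi(F_{ij}(c))/2}}.
\end{equation}
\end{definition}

This is the reduction modulo two of the evaluation in \cite{RW20}, so it lies in $R$. It has the same form as the evaluation of unoriented foams in \cite{KR21,KPRS23}.

Let $s$ be a variable of degree $2$. For $r\in R$ put $r^s=r(X_1+s,\dots,X_N+s)$. For a foam $F$, possibly with boundary, define $F^s$ by adding $s$ to every variable in every decoration. It is an $\F[s]$-linear combination of foams. We extend both operations $\F[s]$-linearly. They are involutions, because $s+s=0$.

\begin{lemma}\label{lem:sym}
Let $F$ be a closed foam.
\begin{enumerate}
\item The evaluation of $F$ is unchanged by a reflection of $\R^3$, and by reversing all orientations in $F$.
\item We have $\langle F^s\rangle=\langle F\rangle^s$.
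\end{enumerate}
\end{lemma}

\begin{proof}
Formula \eqref{eq:eval} uses neither the embedding nor the orientations. Its denominators do not change when $s$ is added to all the $X_i$.
\end{proof}

\subsection{Decomposition relations}

Let $V,W$ be webs in a rectangle with the same endpoints. Consider the graded $R$-module spanned by foams from $V$ to $W$. Its quotient by the combinations all of whose closures evaluate to zero is denoted $\Hom(V,W)$. These modules form a category, to which we add grading shifts and finite direct sums. Isomorphisms are required to have degree zero. The \emph{state space} of a closed web $\Gamma$ is $\Hom(\varnothing,\Gamma)$.

Write $[n]=q^{n-1}+q^{n-3}+\dots+q^{1-n}$, where $q$ denotes the grading shift. Let $B_i$ be the web on upward thin strands in which strands $i$ and $i+1$ merge into an edge of thickness two and split again. We use the following results of Robert and Wagner.

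\begin{theorem}[\cite{RW20}]\label{thm:RW}
State spaces are finitely generated free graded $R$-modules. There are local isomorphisms
\begin{equation}\label{eq:hecke}
B_iB_i\cong[2]B_i,\qquad
B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i,
\end{equation}
and $B_iB_j\cong B_jB_i$ for $|i-j|>1$. A thin circle is isomorphic to $[N]$ copies of the empty web. The two-strand web $B_1$, with its left or right strand closed up, is isomorphic to $[N-1]$ copies of a thin strand.
\end{theorem}

These isomorphisms come from foam identities with integer coefficients, which remain valid modulo two. The state spaces defined here are the reductions of the integral ones.

\section{State spaces with four endpoints}\label{sec:states}

Let $\cC$ be the category above for webs with four thin endpoints, placed and oriented as for a tangle. Its two simplest objects are
\[
I=\begin{tikzpicture}[baseline=0.45cm]
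\draw[->] (0,0) node[below]{\scriptsize$1$} -- (0,1.1) node[above]{\scriptsize$3$};
\draw[->] (0.8,0) node[below]{\scriptsize$2$} -- (0.8,1.1) node[above]{\scriptsize$4$};
\end{tikzpicture}
\qquad\text{and}\qquad
B=\begin{tikzpicture}[baseline=0.45cm]
\draw (0,0) node[below]{\scriptsize$1$} -- (0.4,0.35) -- (0.8,0) node[below]{\scriptsize$2$};
\draw[double] (0.4,0.35) -- (0.4,0.75);
\draw[->] (0.4,0.75) -- (0,1.1) node[above]{\scriptsize$3$};
\draw[->] (0.4,0.75) -- (0.8,1.1) node[above]{\scriptsize$4$};
\end{tikzpicture}.
\]
The undecorated foams $\zip\colon I\to B$ and $\unzip\colon B\to I$ create and remove the thick edge. Both have degree one. Let $\cA\subset\cC$ be the full subcategory of direct sums of shifts of $I$ and $B$.

Let $x_i$ denote a dot next to the $i$-th endpoint. It commutes with all morphisms of $\cC$. By \eqref{eq:eval}, an element of $R[x_1,\dots,x_4]$ acts by zero on a web if it vanishes for every coloring of that web. The pigments which enter a web are the same as those which leave it. Therefore
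\begin{equation}\label{eq:central}
p(x_i)=0,\qquad x_1+x_2=x_3+x_4,\qquad x_1x_2=x_3x_4
\end{equation}
on every object of $\cC$.

We use the second relation to eliminate $x_4$, and regard $\cC$ as linear over
\[
A=R[x_1,x_2,x_3]/(p(x_1)).
\]
Division with remainder in $R[x_1,x_2][x]$ gives
\begin{equation}\label{eq:division}
p(x)=(x+x_1)(x+x_2)\bigl(x^{N-2}+g_1x^{N-3}+\dots+g_{N-2}\bigr)+u\,(x+x_1)+p(x_1).
\end{equation}
Passing from $E_1,\dots,E_N$ to $g_1,\dots,g_{N-2},u,p(x_1)$ is an invertible change of variables over $\F[x_1,x_2]$. Put
\[
t=x_1,\qquad a=x_1+x_3=x_2+x_4,\qquad b=x_2+x_3=x_1+x_4.
\]
Then $A$ is a polynomial ring on generators of positive degree:
\begin{equation}\label{eq:A}
A=A_0[t],\qquad A_0=\F[a,b,u,g_1,\dots,g_{N-2}].
\end{equation}
Note that $u$ is the divided difference $(p(x_1)+p(x_2))/(x_1+x_2)$, and that $p(x_2)=u(a+b)$ in $A$.

\begin{proposition}\label{prop:presentation}
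We have $\unzip\circ\zip=b\cdot\id_I$ and $\zip\circ\unzip=b\cdot\id_B$. The morphism spaces between $I$ and $B$ are the cyclic $A$-modules
\begin{align*}
\End(I)&=A/(a,bu)\cdot\id_I, & \Hom(I,B)&=A/(a,u)\cdot\zip,\\
\End(B)&=A/(u,ab)\cdot\id_B, & \Hom(B,I)&=A/(a,u)\cdot\unzip.
\end{align*}
\end{proposition}

\begin{proof}
Record the pigments at the endpoints in the order $1,2,3,4$. The colorings of $I$ are $(i,j,i,j)$, with $i,j$ arbitrary. The colorings of $B$ are $(i,j,i,j)$ and $(i,j,j,i)$, with $i\ne j$.

Each of the two composites has one coloring for each pattern $(i,j,i,j)$ with $i\neq j$, and no others. Its surface $F_{ij}$ is an annulus, while in the identity foam it is a pair of disks. The other bicolored surfaces have the same Euler characteristics as in the identity foam. So in any closure the composite contributes an extra factor $X_i+X_j$, which is the value of $b$. On the remaining colorings of $I$ and of $B$, the value of $b$ is zero. This proves the first assertion.

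The elements $a,bu$ vanish on all colorings of $I$, and $u,ab$ vanish on all colorings of $B$. So each of the four cyclic modules maps to the corresponding morphism space. We have
\begin{align*}
A/(a,bu)&=R[x_1,x_2]/(p(x_1),p(x_2)),\\
A/(a,u)&=R[x_1,x_2]/(p(x_1),u),\\
A/(u,ab)&=R[x_1,x_2,x_3]/\bigl(p(x_1),u,(x_3+x_1)(x_3+x_2)\bigr).
\end{align*}
Since $u$ is monic of degree $N-1$ in $x_2$, these are free $R$-modules. Taking the degrees of $\zip$ and $\unzip$ into account, their graded ranks are $q^{2N-2}$ times
\[
[N]^2,\qquad [N][N-1],\qquad [2][N][N-1].
\]
Bending foams identifies $\Hom(V,W)$, for $V,W\in\{I,B\}$, with the state space of $\cl(VW)$ shifted by $q^{2N-2}$. By Theorem~\ref{thm:RW}, the morphism spaces have the same three graded ranks. It is thus enough to prove that the four maps are injective.

Let $V$ be $I$ or $B$. After extending scalars to the field $\F(X_1,\dots,X_N)$, the ring listed for $\End(V)$ becomes the algebra of functions on the colorings of $V$. Suppose that $f\cdot\id_V=0$, and let $f'\in A$. Decorate the closed foam $\cl(VV)\times S^1$ by $ff'$. Its colorings correspond to those of $V$, and its bicolored surfaces are unions of tori. Hence $\sum_c f(c)f'(c)=0$. As $f'$ is arbitrary, $f$ vanishes on every coloring. By freeness, $f$ is zero in the listed ring.

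Finally, if $f\cdot\zip=0$ or $f\cdot\unzip=0$, then $fb\cdot\id_I=0$. So $fb\in(a,bu)$, and $f\in(a,u)$ by \eqref{eq:A}.
\end{proof}

In particular, the only nonzero morphisms of degree at most zero among $I$ and $B$ are the two identities.

\begin{proposition}\label{prop:reduce}
A left or right partial closure of a product of the webs $B_i$ is isomorphic to an object of $\cA$.
\end{proposition}

\begin{proof}
We treat right closures, the other case being the same. Let $H_n$ be the Hecke algebra over $\Z[q,q^{-1}]$, presented by generators $B_1,\dots,B_{n-1}$, the relations \eqref{eq:hecke} and far commutativity. By Theorem~\ref{thm:RW}, closing the last $n-2$ strands defines a linear map $\tr_n$ from $H_n$ to the split Grothendieck group of $\cC$. For $n>2$ and $y,y'\in H_{n-1}$ we have
\[
\tr_n(y)=[N]\tr_{n-1}(y),\qquad \tr_n(yB_{n-1}y')=[N-1]\tr_{n-1}(yy').
\]
Since $H_n=H_{n-1}+H_{n-1}B_{n-1}H_{n-1}$, the image of $\tr_n$ lies in the span of the classes of $I$ and $B$.

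Degree zero morphism spaces in $\cC$ are finite-dimensional, so the idempotent completion of $\cC$ has the Krull--Schmidt property. The objects $I$ and $B$ are indecomposable there, by Proposition~\ref{prop:presentation}. An object whose class lies in their span is therefore a direct sum of their shifts.
\end{proof}

Reflecting the rectangle in its horizontal axis and reversing all orientations is an operation on webs and foams. By Lemma~\ref{lem:sym}(1), it takes combinations whose closures all vanish to combinations with the same property. So it defines an $R$-linear, degree-preserving functor $\rho\colon\cC\to\cC$. For the same reason, it identifies the state space of a closed web with that of its image, naturally with respect to foams.

Let $\cA_0\subset\cA$ be the subcategory whose morphisms are matrices of $A_0$-multiples of $\id_I$, $\id_B$, $\zip$ and $\unzip$.

\begin{proposition}\label{prop:action}
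Every morphism of $\cA$ is uniquely a finite sum $\sum_kf_kt^k$ with $f_k$ in $\cA_0$. The functor $\rho$ is the identity on $\cA_0$, and $\rho(t)=t+a$.
\end{proposition}

\begin{proof}
The ideals in Proposition~\ref{prop:presentation} are generated by elements of $A_0$, which gives the first claim.

The functor $\rho$ fixes $I$, $B$, $\zip$ and $\unzip$. It exchanges $x_1$ with $x_3$, and $x_2$ with $x_4$. So it fixes $a$ and $b$, and sends $t$ to $x_3=t+a$. By \eqref{eq:division}, the elements $u$ and $g_i$ are polynomials over $R$ in $x_1+x_2$ and $x_1x_2$. These two are fixed, by \eqref{eq:central}.
\end{proof}

\begin{remark}\label{rem:signs}
Over $\Z$ the element $a$ is $x_1-x_3$, and exchanging the endpoints sends it to $-a$. The action on $\cA_0$ is then no longer trivial, and the arguments below do not apply.
\end{remark}

\section{Mutation and $GL(N)$ homology}\label{sec:mutation}

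\subsection{Complexes of tangles}

To a crossing one assigns the two-term complex given by $\zip$ or by $\unzip$. The choice, and the grading shifts, depend only on the sign of the crossing. Gluing these complexes gives a complex $C(T)$ over $\cC$ for a tangle $T$. Since $\rho$ preserves the signs of crossings,
\begin{equation}\label{eq:rhoC}
C(\rho(T))=\rho(C(T)).
\end{equation}

For a link diagram $D$, passing to state spaces gives a complex $C_N(D)$ of free graded $R$-modules. Its homotopy type is an invariant $C_N(L)$ of the link, see \cite{QR16,RW20,ETW18}. The homology of $C_N(L)\otimes_R\F$, where all $E_i$ act by zero, is $GL(N)$ homology with coefficients in $\F$. For a knot, \emph{reduced} homology is obtained by also setting the dot at a base point to zero. It does not depend on the base point.

Gluing to the resolutions of a fixed tangle $T'$ is additive and functorial. So a homotopy equivalence $C(T_1)\simeq C(T_2)$ induces one between $C_N(\cl(T'T_1))$ and $C_N(\cl(T'T_2))$. The induced maps and homotopies commute with the dots $x_i$.

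The next lemma is standard.

\begin{lemma}\label{lem:slide}
If $T$ has an arc from $1$ to $3$, then multiplication by $a$ is null-homotopic on $C(T)$.
\end{lemma}

\begin{proof}
At one crossing, use whichever of $\zip$ and $\unzip$ is not the differential as a homotopy. By Proposition~\ref{prop:presentation}, its commutator with the differential is the sum of the dots at the two ends of either strand of that crossing. It commutes with the differentials at the other crossings. Add these homotopies over all passages of the arc through a crossing. The intermediate dots cancel in pairs, leaving $x_1+x_3$.
\end{proof}

\subsection{Component-preserving mutations}

\begin{proposition}\label{prop:key}
Let $(C,d)$ be a bounded complex over $\cA$ on which multiplication by $a$ is null-homotopic. Then $C\simeq\rho(C)$.
\end{proposition}

\begin{proof}
Since $a$ is central, the hypothesis is preserved by homotopy equivalence. By Gaussian elimination \cite{BN07}, we may assume that no matrix entry of $d$ is an identity. Then every nonzero entry has positive degree, when viewed as a morphism between unshifted copies of $I$ and $B$. Choose $h$, of homological degree $-1$ and internal degree $2$, with $dh+hd=a$.

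Using Proposition~\ref{prop:action}, define an additive operation $\partial$ of degree $-2$ on morphisms by
\[
\partial(ft^k)=f\cdot\frac{(t+a)^k+t^k}{a},\qquad f\text{ in }\cA_0.
\]
The fraction is computed in the polynomial ring $\F[a,t]$. Checking on monomials gives
\[
\rho(f)=f+a\,\partial(f),\qquad \partial(ff')=\partial(f)f'+\rho(f)\,\partial(f')
\]
for all composable morphisms $f,f'$ of $\cA$. Applying $\partial$ to $d^2=0$ gives $\rho(d)\,\partial(d)=\partial(d)\,d$. Put
\[
\varphi=1+\partial(d)\,h.
\]
This map preserves both gradings, and
\[
\rho(d)\varphi+\varphi d=\rho(d)+d+\partial(d)(dh+hd)=a\,\partial(d)+a\,\partial(d)=0.
\]
So $\varphi$ is a chain map from $C$ to $\rho(C)$. These complexes have the same terms, and we show that $\varphi$ is invertible.

Let $J$ be the ideal of $\cA$ generated by $\zip$, $\unzip$ and the elements of positive degree in $A_0$. It is preserved by $\partial$. Modulo $J$, each of $I$ and $B$ has endomorphism ring $\F[t]$, there are no morphisms between them, and $\partial$ is differentiation in $t$. Write
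\[
d\equiv d_1t+d_2t^2+\cdots,\qquad h\equiv h_0+h_1t+\cdots\pmod J,
\]
where the coefficients are matrices over $\F$. The coefficient of $t^2$ in $d^2=0$ gives $d_1^2=0$. Since $a\in J$, the coefficient of $t$ in $dh+hd=a$ gives $d_1h_0=h_0d_1$. Hence $(d_1h_0)^2=0$.

Modulo $J$ and $t$ we have $\varphi\equiv1+d_1h_0$, and so $\varphi^2\equiv1$. Thus $\varphi^2+1$ preserves the grading, while all its nonzero entries have positive degree. Such a matrix is strictly triangular when the summands are ordered by their shifts. It is therefore nilpotent, and $\varphi$ is invertible.
\end{proof}

\begin{theorem}\label{thm:main}
Let $N\ge2$, and let $L^\pi$ be obtained from $L$ by a component-preserving mutation. Then $C_N(L)$ and $C_N(L^\pi)$ are homotopy equivalent complexes of graded modules over $\F[E_1,\dots,E_N]$. Mutant knots have isomorphic bigraded $GL(N)$ homology over $\F$, both reduced and unreduced.
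\end{theorem}

\begin{proof}
Let $T$ be a partial closure with an arc from $1$ to $3$. By Proposition~\ref{prop:reduce}, $C(T)$ is isomorphic to a complex over $\cA$. Lemma~\ref{lem:slide}, Proposition~\ref{prop:key} and \eqref{eq:rhoC} then give
\begin{equation}\label{eq:local}
C(T)\simeq C(\rho(T)).
\end{equation}

By Lemma~\ref{lem:components}, it suffices to treat $\pi=\pi_{\mathrm{in}}$ and $\pi=\pi_{\mathrm{out}}$. Choose $T$ and $T'$ as in Lemma~\ref{lem:form}. In the first case, apply \eqref{eq:local} to $T$ and glue to $T'$.

In the second case, apply \eqref{eq:local} to $T'$. This shows that $C_N(L)\simeq C_N(\cl(\rho(T')T))$. Applying $\rho$ to the whole of this last diagram does not change its complex, by Lemma~\ref{lem:sym}(1). The resulting diagram is $\cl(T'\rho(T))$, up to planar isotopy, and it represents $L^\pi$.

Every mutation of a knot is component-preserving. For reduced homology, place the base point at an endpoint of the tangle in each step. The equivalences respect the dot there.
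\end{proof}

The theorem persists under any change of the ground ring $R\to S$. So it also covers all deformations of $GL(N)$ homology over fields of characteristic two.

\subsection{Arbitrary mutations}

Now let $N$ be a power of two. Let $S$ be the quotient of $R$ by those $E_i$ with $i<N$ for which $N-i\notin\{1,2,4,\dots\}$. Over $S$,
\[
p(x)=x^N+E_{N/2}\,x^{N/2}+\dots+E_{N-1}\,x+E_N
\]
is an additive polynomial plus a constant. For $N=2$ we have $S=R$, and for $N=4$ we have $S=R/(E_1)$.

\begin{theorem}\label{thm:power}
If $N$ is a power of two, then $C_N(L)\otimes_RS\simeq C_N(L^\pi)\otimes_RS$ for every mutation of a link $L$. In particular, $L$ and $L^\pi$ have isomorphic bigraded $GL(N)$ homology over $\F$.
\end{theorem}

\begin{proof}
For a combination $\omega=\sum r_iF_i$ of foams from $V$ to $W$, put $\omega^s=\sum r_i^sF_i^s$. Suppose that $\omega$ is zero in $\cC$. For any foam $G$ that closes it up, Lemma~\ref{lem:sym}(2) gives
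\[
\langle\omega^s\cup G\rangle=\langle\omega\cup G^s\rangle^s=0.
\]
So the coefficient of each power of $s$ in $\omega^s$ is zero in $\cC$. The operation $\omega\mapsto\omega^s$ respects composition. Substituting the central element $a$ for $s$ therefore gives an additive, degree-preserving functor $\theta\colon\cC\to\cC$.

The functor $\theta$ fixes all objects and all undecorated foams. It sends $x_i$ to $x_i+a$, and it sends the coefficients of $p(x)$ to those of $p(x+a)$. Over $S$, additivity and \eqref{eq:central} give
\[
p(x+a)=p(x)+p(x_1)+p(x_3)=p(x).
\]
Hence $\theta$ descends to an $S$-linear functor on $\cC\otimes_RS$.

Adding $a$ exchanges $x_1$ with $x_3$, and $x_2$ with $x_4$. The category $\cA\otimes_RS$ is generated over $S$ by the dots, $\zip$ and $\unzip$. So $\theta$ and $\rho$ agree on it.

Let $T$ be a partial closure, and choose a complex $C$ over $\cA$ isomorphic to $C(T)$. The differential of $C(T)$ consists of undecorated foams, so $\theta$ fixes $C(T)$. Over $S$ we obtain
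\[
C(\rho(T))\cong\rho(C)=\theta(C)\cong\theta(C(T))=C(T).
\]
By Lemma~\ref{lem:form}, this proves the theorem for both reversing involutions, and hence for their product.
\end{proof}

\begin{example}\label{ex:odd}
Wehrli's example \cite{Weh03} shows that the hypothesis on components in Theorem~\ref{thm:main} is needed when $N$ is odd. Let $K$ be a trefoil and $U$ the unknot. The links $K\sqcup K$ and $(K\#K)\sqcup U$ are mutants.

Set all $E_i$ to zero, ignore gradings, and put $\cO=\F[x_1]/(x_1^N)$. For a suitable choice of $K$, the complex of its two-strand braid reduces to
\[
I\xrightarrow{\ \zip\ }B\xrightarrow{\ a\ }B\xrightarrow{\ b\ }B.
\]
After closing up, $B$ becomes $\cO[x_2]/(u)$. The first map is then onto, with kernel free of rank one over $\cO$. The second is zero and the third is $x_1+x_2$. Setting $x_2=x_1$ in $u$ gives $Nx_1^{N-1}=x_1^{N-1}$. So the complex of $K$ is equivalent over $\cO$ to $\cO\oplus M$, where $M$ is the cone of $x_1^{N-1}$ on $\cO$.

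The homology of $M$ has dimension $2N-2$, and $M\otimes_{\cO}M\cong M\oplus M$. Connected sum corresponds to tensor product over $\cO$, and disjoint union to tensor product over $\F$. The homologies of the two links therefore have dimensions $(3N-2)^2$ and $N(9N-8)$. These differ by $4N-4$.
\end{example}

\section{Triply graded homology}\label{sec:homfly}

The triply graded theory does not involve the polynomial $p$. The translation used for Theorem~\ref{thm:power} can then be made directly on its chain complex. We recall Rasmussen's form \cite[Section 2]{Ras15} of the definition in \cite{KR08b}, with coefficients in $\F$. For its description by Soergel bimodules see \cite{Kho07}, and for the integral theory see \cite{Kra10}.

Let $D$ be a connected closed braid diagram. Take a variable $x_e$ for each edge $e$ of the underlying four-valent graph. At a crossing $v$, let $i,j$ be the incoming edges and $k,l$ the outgoing ones, each pair listed from left to right. Put
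\[
\ell_v=x_i+x_j+x_k+x_l,\qquad a_v=x_i+x_k,\qquad b_v=x_j+x_k.
\]
The \emph{edge ring} $R_D$ is the quotient of $\F[x_e]$ by all the $\ell_v$. Consider the two-term complexes
\[
R_D\xrightarrow{\ a_v\ }R_D\qquad\text{and}\qquad R_D\xrightarrow{\ a_vb_v\ }R_D.
\]
The pair $(1,b_v)$ is a chain map from the first to the second, and $(b_v,1)$ is a chain map in the other direction. The sign of $v$ selects one of these maps, which we view as a double complex. Let $C_\infty(D)$ be the tensor product of these double complexes over $R_D$.

Take homology first for the differentials inside the two-term complexes, and then for the maps between them. The result is the \emph{middle} triply graded homology. All grading shifts depend only on the signs of the crossings and the number of strands. The reduced version uses the subring of $R_D$ generated by the sums $x_e+x_{e'}$. The unreduced version is the tensor product of the middle one with a fixed two-dimensional graded space.

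\begin{theorem}\label{thm:homfly}
The middle, reduced and unreduced triply graded homologies over $\F$ are preserved by every mutation of a link.
\end{theorem}

\begin{proof}
It suffices to treat a reversing involution $\pi$. By Lemma~\ref{lem:form}, $L$ is the closure $D$ of a braid word $\beta'\beta$ on $m+2+n$ strands, where $\beta'$ uses only the first $m+2$ strands and $\beta$ only the last $n+2$. The mutant is the closure $D'$ of the word obtained by reading $\beta$ backwards. After inserting cancelling pairs of crossings, we may assume that each of $\beta$ and $\beta'$ contains every generator available to it.

Then $D$ is connected, and exactly four of its edges join a crossing of $\beta$ to a crossing of $\beta'$. Denote their variables by $x_1,\dots,x_4$, according to their positions as endpoints of the partial closure of $\beta$. Call an edge \emph{inner} if both its ends are at crossings of $\beta$. In the sum of the $\ell_v$ over the crossings of $\beta$, each inner edge occurs twice. Hence $x_1+x_2+x_3+x_4=0$ in $R_D$. As before, adding $a=x_1+x_3$ exchanges $x_1$ with $x_3$, and $x_2$ with $x_4$. The same statements hold for $D'$.

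The operation $\rho$ matches the inner edges of $D$ with those of $D'$. Match all other edges by their positions relative to $\beta'$. Define $\Phi\colon R_{D'}\to R_D$ by
\[
\Phi(x_e)=\begin{cases}x_e+a&\text{if $e$ is inner},\\ x_e&\text{otherwise.}\end{cases}
\]
At a crossing of $\beta'$ nothing changes. Let $v$ be a crossing of $\beta$, with edges $i,j,k,l$ in $D$. The variables at the corresponding crossing of $D'$, listed in the same standard order, are sent to
\[
x_k+a,\qquad x_l+a,\qquad x_i+a,\qquad x_j+a.
\]
For inner edges this is the definition. For the four connecting edges it holds because $\rho$ permutes their positions by $(13)(24)$.

It follows that $\Phi(\ell_v)=\ell_v=0$, so $\Phi$ is well defined. Moreover,
\[
\Phi(a_v)=x_k+x_i=a_v,\qquad \Phi(b_v)=x_l+x_i=b_v.
\]
The same formula with $D$ and $D'$ exchanged defines an inverse of $\Phi$. Both maps preserve degrees and the subrings generated by the sums $x_e+x_{e'}$. The two diagrams have the same number of strands, and corresponding crossings have the same sign. Thus $\Phi$ induces an isomorphism $C_\infty(D')\cong C_\infty(D)$ of graded double complexes, and likewise for the reduced complexes.
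\end{proof}

\begin{thebibliography}{BHMV95}

\bibitem[BN07]{BN07}
D.~Bar-Natan.
Fast Khovanov homology computations.
\emph{J. Knot Theory Ramifications}, 16(3):243--255, 2007.

\bibitem[BHMV95]{BHMV95}
C.~Blanchet, N.~Habegger, G.~Masbaum, and P.~Vogel.
Topological quantum field theories derived from the Kauffman bracket.
\emph{Topology}, 34(4):883--927, 1995.

\bibitem[Blo10]{Blo10}
J.~Bloom.
Odd Khovanov homology is mutation invariant.
\emph{Math. Res. Lett.}, 17(1):1--10, 2010.

\bibitem[ETW18]{ETW18}
M.~Ehrig, D.~Tubbenhauer, and P.~Wedrich.
Functoriality of colored link homologies.
\emph{Proc. Lond. Math. Soc.}, 117(5):996--1040, 2018.

\bibitem[FM12]{FM12}
B.~Farb and D.~Margalit.
\emph{A primer on mapping class groups}.
Princeton University Press, 2012.

\bibitem[Jae11]{Jae11}
T.~Jaeger.
Khovanov--Rozansky homology and Conway mutation, 2011.
arXiv:1101.3302.

\bibitem[Kho07]{Kho07}
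M.~Khovanov.
Triply-graded link homology and Hochschild homology of Soergel bimodules.
\emph{Internat. J. Math.}, 18(8):869--885, 2007.

\bibitem[KPRS23]{KPRS23}
M.~Khovanov, J.~H. Przytycki, L.-H. Robert, and M.~Silvero.
A topological theory for unoriented $SL(4)$ foams.
arXiv preprint, July 2023.

\bibitem[KR08a]{KR08a}
M.~Khovanov and L.~Rozansky.
Matrix factorizations and link homology.
\emph{Fund. Math.}, 199(1):1--91, 2008.

\bibitem[KR08b]{KR08b}
M.~Khovanov and L.~Rozansky.
Matrix factorizations and link homology II.
\emph{Geom. Topol.}, 12(3):1387--1425, 2008.

\bibitem[KR21]{KR21}
M.~Khovanov and L.-H. Robert.
Foam evaluation and Kronheimer--Mrowka theories.
\emph{Adv. Math.}, 376:107433, 2021.

\bibitem[Kra10]{Kra10}
D.~Krasner.
Integral HOMFLY-PT and $sl(n)$-link homology.
\emph{Int. J. Math. Math. Sci.}, 2010.

\bibitem[KWZ19]{KWZ19}
A.~Kotelskiy, L.~Watson, and C.~Zibrowius.
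Immersed curves in Khovanov homology, 2019.
arXiv:1910.14584.

\bibitem[KWZ26]{KWZ26}
A.~Kotelskiy, L.~Watson, and C.~Zibrowius.
On mutation invariance in Khovanov homology.
Preprint, 2026.

\bibitem[QR16]{QR16}
H.~Queffelec and D.~E.~V. Rose.
The $\mathfrak{sl}_n$ foam 2-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality.
\emph{Adv. Math.}, 302:1251--1339, 2016.

\bibitem[QRSW22]{QRSW22}
Y.~Qi, L.-H. Robert, J.~Sussan, and E.~Wagner.
Symmetries of $\mathfrak{gl}_N$-foams, 2022.
arXiv:2212.10106.

\bibitem[Ras15]{Ras15}
J.~Rasmussen.
Some differentials on Khovanov--Rozansky homology.
\emph{Geom. Topol.}, 19(6):3031--3104, 2015.

\bibitem[RW20]{RW20}
L.-H. Robert and E.~Wagner.
A closed formula for the evaluation of foams.
\emph{Quantum Topol.}, 11(3):411--487, 2020.

\bibitem[Sal18]{Sal18}
A.~Saltz.
Mutation-invariance of Khovanov--Floer theories.
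arXiv preprint, 2018.

\bibitem[Shu14]{Shu14}
A.~Shumakovitch.
Torsion of Khovanov homology.
\emph{Fund. Math.}, 225:343--364, 2014.

\bibitem[Wan21]{Wan21}
J.~Wang.
On $\mathfrak{sl}(N)$ link homology with mod $N$ coefficients, 2021.
arXiv:2111.02287.

\bibitem[Weh03]{Weh03}
S.~Wehrli.
Khovanov homology and Conway mutation, 2003.
arXiv:math/0301312.

\bibitem[Weh10]{Weh10}
S.~Wehrli.
Mutation invariance of Khovanov homology over $\mathbb{F}_2$.
\emph{Quantum Topol.}, 1(2):111--128, 2010.

\end{thebibliography}

\end{document}
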